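\documentclass[10pt, a4paper, reqno, oneside]{amsart}

\usepackage{amsmath, amsfonts, amsthm, amssymb, mathtools, enumitem, fullpage}
\usepackage[mathscr]{euscript}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}
\setlist[itemize]{noitemsep, topsep=1pt, leftmargin=20pt}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmint}{Theorem}
\renewcommand{\thethmint}{\Alph{thmint}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
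\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}

\title{On the structure and the asymptotic soliton \\ of ancient homogeneous Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the universal cover of every ancient homogeneous Ricci flow is the product of a compact ancient solution and a flat factor, and that its blow-downs converge, without passing to a subsequence, to a gradient shrinking Ricci soliton. We also determine which limits occur and parametrize the solutions that emanate from them. The limit need not be locally isometric to any globally homogeneous space.
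\end{abstract}

\maketitle

\section{Introduction}

A solution $g(t)$ to the Ricci flow is \emph{ancient} if its interval of definition is unbounded from below, and \emph{homogeneous} if each of its metrics has a transitive isometry group. The geometry of an ancient solution in the distant past is recorded by its \emph{blow-downs}
$$
g^{\tau}(t) \coloneqq \tfrac1{\tau}\, g(\tau t) \, , \quad \tau \to +\infty \, ,
$$
which one expects to become self-similar. For non-collapsed Type-I solutions this is true along a sequence \cite{Na10, CZ11}. B\"ohm, Lafuente and Simon proved that ancient homogeneous flows are of Type-I, and that the non-collapsed ones on compact manifolds emanate from a unique Einstein metric \cite[Corollary 2, Theorem 3]{BLS19}. For immortal homogeneous flows, neither compactness nor non-collapsing is needed: blow-downs subconverge to expanding solitons \cite{BL18}, and uniqueness of the limit is shown in the recent preprint \cite{CCZ26}. \smallskip

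Less is known about collapsed ancient solutions. The main theorem of Krishnan and Pediconi \cite{KP26} states that, on a \emph{compact} manifold, an ancient homogeneous flow has \emph{some} sequence of blow-downs converging to a gradient shrinking soliton. We remove both restrictions.

\begin{thmint} \label{thm:A}
The blow-downs $g^{\tau}(t)$ of any ancient homogeneous Ricci flow converge locally in the $\mathcal{C}^{\infty}$-topology, as $\tau \to +\infty$, to a gradient shrinking Ricci soliton.
\end{thmint}

The notion of convergence is the one used in \cite{KP26}, in which metrics are pulled back to a tangent ball by the exponential map (see Section \ref{subsect:conv}). The non-compact case rests on our second main result.

\begin{thmint} \label{thm:B}
The universal cover of any ancient homogeneous Ricci flow is a Riemannian product $\R^k \times (M_0,g_0(t))$, where $k \geq 0$, $\R^k$ is flat, and $M_0$ is compact (possibly a point).
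\end{thmint}

It was observed in \cite{BLS19, KP26} that all known examples have this form. As far as we know, the statement had been proved only for aspherical manifolds (see \cite[Section 1]{KP26}). On the compact factor, we obtain convergence of the metric tensors themselves.

\begin{thmint} \label{thm:C}
Let $g(t)$ be an ancient homogeneous Ricci flow on a compact, simply connected manifold $M$. There is a subspace $\ft$ of the center of its Lie algebra of Killing fields, of dimension $s \geq 0$, such that as $t \to -\infty$:
\begin{itemize}
\item[i)] $\frac1{|t|}g(t)$ converges smoothly to a positive semidefinite tensor whose kernel is spanned by $\ft$, and which induces a metric $x_{\infty}$ with $\Ric(x_{\infty}) = \frac12 x_{\infty}$ on the local quotient $M/\ft$;
\item[ii)] the unscaled restriction $g(t)|_{\ft}$ converges to an inner product $\hat g_{\infty}$;
\item[iii)] $\big(M,\frac1{|t|}g(t)\big)$ converges in the Gromov--Hausdorff topology to $M/\sT$ with the metric induced by $x_{\infty}$, where $\sT$ is the closure of $\exp(\ft)$.
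\end{itemize}
Moreover, $g^{\tau}(t)$ converges locally in the $\mathcal{C}^{\infty}$-topology to $\R^s \times (M/\ft, |t|\,x_{\infty})$ as $\tau \to +\infty$.
\end{thmint}

In particular, the collapsing directions do not depend on a sequence of times, and they are exact symmetries of the solution. Both questions were raised by Krishnan, Pediconi and Sbiti \cite{KPS25}. They obtained the symmetry for certain diagonal solutions with a unique collapsing torus, and the Gromov--Hausdorff convergence when that torus is unique, maximal and isometric. \smallskip

Theorem \ref{thm:C} is sharp. By Theorem \ref{thm:param}, every triple $(\ft, \hat g_{\infty}, x_{\infty})$ occurs, and the description of all ancient homogeneous flows reduces to that of the unstable sets of the Einstein metrics $x_{\infty}$. This extends the existence theorem of Pediconi and Sbiti \cite{PS22} (see also \cite{LW17}) to non-closed subgroups, and provides a converse. The non-closed case cannot be avoided: Example \ref{ex:irr} is an ancient flow on $S^3 \times S^3$ whose Gromov--Hausdorff limit is not Einstein and whose limit soliton has no globally homogeneous model. Hence the refined statements \cite[Theorems 4.1 and 5.1]{KP26} require a correction (see Remark \ref{rem:KP}). Our proofs do not use the results of \cite{KP26}. \smallskip

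The argument has three parts. First, the distance distortion estimate forces the isometry group to have polynomial growth, and we use this to bound the bracket of the \emph{full} isometry algebra by $C|t|^{-1/2}$ (Theorem \ref{thm:bracket}). If the bound failed, it would fail by a power of $|t|$. Shi's estimates would then give a new symmetry up to an error smaller than every power of $|t|$. Errors grow at most polynomially along a Type-I flow, so this is incompatible with having started from the full isometry algebra. Second, the bracket bound shows that the quotient by the nilradical is compact and does not collapse. A Poincar\'e inequality on this quotient compares two quantities that are monotone in opposite directions, and yields a parallel vector field when $M$ is non-compact. Third, in the compact case the flow becomes an exponentially small perturbation of an analytic gradient flow, and we conclude by the {\L}ojasiewicz inequality, as was done under further hypotheses in \cite{BLS19, KPS25}. \smallskip

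Section \ref{sect:prel} contains the preliminaries, and Section \ref{sect:bracket} the bracket bound. Theorem \ref{thm:B} is proved in Section \ref{sect:split}, and Theorems \ref{thm:C} and \ref{thm:A} in Section \ref{sect:conv}. Section \ref{sect:param} treats the converse problem and the example. Two facts on ordinary differential equations are proved in Appendix \ref{sect:app}.

\section{Preliminaries} \label{sect:prel}

All manifolds are connected, and we use the following conventions:
\begin{itemize}
\item $\nabla$ is the Levi-Civita connection and $\mathtt{d}_g$ is the distance of $g$;
\item $|\cdot|$ is the full tensor norm, so that $|F|^2 = \sum_{i,j}F_{ij}^2$ for a $2$-form;
\item $c, C$ are positive constants that may depend on the solution and change from line to line, but do not depend on time.
\end{itemize}

\subsection{Ancient homogeneous Ricci flows and their isometries} \hfill \par

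Let $(M,g(t))$ be an ancient homogeneous Ricci flow. Lifting it and shifting time, we assume that $M$ is simply connected and that $g(t)$ is defined for $t \leq -1$. By forward and backward uniqueness \cite{CZ06, Kot10}, the isometry group of $g(t)$ does not depend on $t$. Let $\sG$ be its identity component and $\sH$ the isotropy group in $\sG$ of a point $o$. Then $\sH$ is compact and connected.

Our theorems are trivial for flat solutions, which we exclude from now on. Then $\scal(g(t))>0$, because $\partial_t \scal = 2|\Ric|^2$ and Ricci-flat homogeneous spaces are flat \cite{AK75}. By \cite[Corollary 2]{BLS19}, we have $|\Rm| \leq C/|t|$. Shi's estimates \cite{Shi89}, the flow equation and the distance distortion estimate \cite[Theorem 17.2]{Ham95} then give, for $t \leq -1$,
\begin{gather}
|\nabla^k \Rm| \leq C_k |t|^{-1-\frac k2} \, , \qquad |t|^{-C} g(-1) \leq g(t) \leq |t|^{C} g(-1) \, , \label{eq:typeI} \\
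\mathtt{d}_{g(t)}(p,p') \leq \mathtt{d}_{g(-1)}(p,p') + C\sqrt{|t|} \quad \text{for all } p,p' \in M \, . \label{eq:dist}
\end{gather}

\begin{lemma} \label{lem:typeR}
For every $X$ in the Lie algebra $\fg$ of $\sG$, the eigenvalues of $\ad X$ are purely imaginary.
\end{lemma}

\begin{proof}
Fix $t$. The volume forms of $g(t)$ and $g(-1)$ differ by a constant factor. By \eqref{eq:dist} and volume comparison for $g(t)$, a $g(-1)$-ball of radius $R$ has volume at most $C(t)\exp\big(CR/\sqrt{|t|}\big)$. As $t$ is arbitrary, $(M,g(-1))$ has subexponential growth. The Haar measure of $\sG$ pushes forward to a multiple of the Riemannian measure, so $\sG$ has subexponential growth as well. By the theorem of Guivarc'h and Jenkins \cite{Gui73, Jen73}, a connected Lie group has exponential growth unless all $\ad X$ have purely imaginary spectrum.
\end{proof}

It follows that the invariant form $Q(X,Y) \coloneqq -\tr(\ad X \ad Y)$ is positive semidefinite. Its kernel is an ideal consisting exactly of the $\ad$-nilpotent elements, hence it is the nilradical $\fn$. Moreover, $\ad X$ is traceless on every ideal and on every quotient of $\fg$. Since $\sH$ is compact and acts effectively, $Q$ is positive definite on its Lie algebra $\fh$. We obtain a reductive decomposition
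$$
\fg = \fh \oplus \fm \, , \quad \fm \coloneqq \fh^{\perp_Q} \supset \fn \, .
$$
Invariant tensor fields on $M$ are identified with $\Ad(\sH)$-invariant tensors on $\fm$. Thus the invariant vector fields form the space $\fm_0 \coloneqq \{X \in \fm : [\fh,X]=0\}$. We write $\mu(X,Y) \coloneqq [X,Y]_{\fm}$ for $X,Y \in \fm$.

\subsection{Curvature and local quotients} \hfill \par

For an invariant metric $g$ and an orthonormal basis $\{E_i\}$ of $\fm$, we have \cite[7.38, 7.39]{Bes08}
\begin{gather}
\Ric(X,X) = \tfrac12 Q(X,X) - \tfrac12 \sum_i |\mu(X,E_i)|^2 + \tfrac14 \sum_{i,j} g(\mu(E_i,E_j),X)^2 \, , \label{eq:ric} \\
\scal = \tfrac12 \tr_g Q|_{\fm} - \tfrac14 |\mu|^2 \, . \label{eq:scal}
\end{gather}
By unimodularity, invariant vector fields are divergence-free. Therefore, integration by parts holds pointwise for invariant tensors. In particular, $\dv(\nabla_XX)=0$ gives $\Ric(X,X) = -\tr(\nabla X \circ \nabla X)$ for an invariant vector field $X$, and so
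\begin{equation} \label{eq:bochner}
\Ric(X,X) \leq \tfrac14|\dd X^{\flat}|^2 \, , \qquad |\nabla X|^2 = \tfrac12|\dd X^{\flat}|^2 - \Ric(X,X) \, .
\end{equation}

An ideal $\fa \subset \fn$ of $\fg$ generates an invariant Riemannian foliation. Its local leaf space, the \emph{local quotient} $M/\fa$, is locally homogeneous. It has the reductive decomposition $\fg/\fa = \fh \oplus \fm/\fa$ and carries the quotient inner product. Formulas \eqref{eq:ric}--\eqref{eq:bochner} hold on $M/\fa$, with $Q$ replaced by minus the Killing form of $\fg/\fa$.

\begin{lemma} \label{lem:ideal}
If $\fa$ is an abelian ideal of $\fg$, then $\det\big(g(t)|_{\fa}\big)$ is non-increasing in $t$. Moreover, the quotient metric $\check g(t)$ on $M/\fn$ satisfies $|\Rm(\check g(t))| \leq C/|t|$.
\end{lemma}

\begin{proof}
Let $\{U_a\}$ and $\{E_i\}$ be orthonormal bases of $\fa$ and of its orthogonal complement in $\fm$. When we sum \eqref{eq:ric} over the $U_a$, the terms containing $[\fm,\fa]$ cancel, and
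$$
\sum_a \Ric(U_a,U_a) = \tfrac14\sum_{a,i,j} g(\mu(E_i,E_j),U_a)^2 = \sum_{i,j}|A_{E_i}E_j|^2 \, ,
$$
where $A$ is the O'Neill tensor of $M \to M/\fa$. This proves the first claim. By O'Neill's formula for sectional curvature, it also bounds the curvature of $M/\fa$ by a dimensional multiple of that of $M$. The same computation applies on local quotients. The second claim follows by dividing out the terms of the lower central series of $\fn$ one at a time, starting with the last.
\end{proof}

\subsection{Local convergence} \label{subsect:conv} \hfill \par

Let $g^{\tau}(t)$ be homogeneous flows with $|\mathrm{sec}(g^{\tau}(-1))| \leq K$. Pull them back to the ball $\mathbb{E} \subset \R^{\dim M}$ of radius $\pi/\sqrt K$, using the exponential map of $g^{\tau}(-1)$ and an orthonormal frame. If these pull-backs converge smoothly on compact subsets of $\mathbb{E} \times (-\infty,0)$ to a flow locally isometric to $g^{\infty}(t)$, we say that $g^{\tau}(t)$ converges to $g^{\infty}(t)$ \emph{locally in the $\mathcal{C}^{\infty}$-topology}. After normalizing $K=1$, this gives convergence in the sense of \cite[Definition 2.5]{KP26}, which goes back to \cite{Lott07}. We use the following criterion (compare \cite{Lau12}).

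\begin{lemma} \label{lem:algconv}
Suppose that the flows $g^{\tau}(t)$ are given by reductive Lie brackets on a fixed vector space $\fh \oplus \fm$ and by inner products on $\fm$. If the brackets converge, and the inner products converge locally uniformly in $t$ to inner products, then $g^{\tau}(t)$ converges locally in the $\mathcal{C}^{\infty}$-topology to the locally homogeneous flow defined by the limit data.
\end{lemma}

\begin{proof}
The geodesic of $g = g^{\tau}(-1)$ with initial velocity $v_0$ is $a(r)\cdot o$, where $a(0)=e$ and $v = a^{-1}a' \in \fm$ solves $g(v',\cdot) = g(v,\mu(v,\cdot))$ with $v(0)=v_0$. If we vary $v_0$ in a direction $\xi$, then $J = a^{-1}\partial_{\xi}a$ solves $J' = \partial_{\xi}v - [v,J]$ with $J(0)=0$. The pull-back of $g^{\tau}(t)$ at $v_0$, evaluated on $(\xi,\xi)$, equals $g^{\tau}(t)(J(1)_{\fm},J(1)_{\fm})$. These two equations and the Ricci flow equation are ODEs that depend smoothly on the data, which proves the claim.
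\end{proof}

\section{A bound for the bracket of the isometry algebra} \label{sect:bracket}

The goal of this section is the following estimate. It is essential that $\fg$ is the full isometry algebra: the estimate fails for the collapsing Berger spheres viewed as left-invariant metrics on $\mathsf{SU}(2)$.

\begin{theorem} \label{thm:bracket}
For all $t \leq -1$, we have $Q|_{\fm} \leq \frac{C}{|t|}\, g(t)$ and $|\mu|_{g(t)}^2 \leq \frac{C}{|t|}$.
\end{theorem}

The second inequality follows from the first by \eqref{eq:scal}. Hence we have to bound the function
$$
q(t) \coloneqq \max\big\{Q(X,X) : X \in \fm \, , \ |X|_{\bar g(t)} = 1\big\} \, , \quad \text{where } \bar g(t) \coloneqq \tfrac1{|t|}g(t) \, .
$$
We first show that maximizers are almost closed when $q$ is large. This is a quantitative relative of the analysis of collapsing directions in \cite{BWZ04, Ped19}. The sign of the Ricci curvature at the largest eigenvalue, which starts the induction below, was exploited in \cite{Boe15}.

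\begin{lemma} \label{lem:closed}
There exist $L, \sigma>0$ with the following property. If $q(t) \geq L$ and $X$ realizes $q(t)$, then $X \in \fm_0$ and, with respect to $\bar g(t)$, we have $|\dd X^{\flat}|^2 \leq C q(t)^{-\sigma}$.
\end{lemma}

\begin{proof}
The form $Q$ induces an $\ad$-invariant inner product on $\fg/\fn$. Choose a $Q$-orthonormal basis $e_1,\dots,e_d$ of $\fm/\fn$ that diagonalizes $\frac1{|t|}\check g(t)$, with eigenvalues $\lambda_1 \leq \dots \leq \lambda_d$. Then $\lambda_1 = 1/q(t)$, and we may assume that $X$ is the horizontal lift of $e_1/\sqrt{\lambda_1}$. Let $\{Y_a\}$ be a $Q$-orthonormal basis of $\fh$, and set $c_{ijk} \coloneqq Q([e_i,e_j],e_k)$ and $\kappa_i \coloneqq \sum_a|[Y_a,e_i]|_Q^2$. Minus the Killing form of $\fg/\fn$ takes the value $2\kappa_i + \sum_{j,k}c_{ijk}^2$ on $(e_i,e_i)$. By \eqref{eq:ric}, the Ricci curvature of the quotient in the direction $e_i$ is
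$$
r_i = \frac{\kappa_i}{\lambda_i} + \frac14\sum_{j,k} c_{ijk}^2\, \frac{\lambda_i^2 - (\lambda_j-\lambda_k)^2}{\lambda_i\lambda_j\lambda_k} \, ,
$$
and $|r_i| \leq C$ by Lemma \ref{lem:ideal}.

Fix $i>j>k$ and put $y_1 = \lambda_j+\lambda_k-\lambda_i$, $y_2 = \lambda_i+\lambda_k-\lambda_j$, $y_3 = \lambda_i+\lambda_j-\lambda_k$. This triple of indices enters $r_i$, $r_j$, $r_k$ with numerators $y_2y_3$, $y_1y_3$, $y_1y_2$, respectively. Since $|y_1| \leq y_2 \leq y_3$, its contribution $p_{ijk}$ to $r_i$ is non-negative and dominates the absolute values of the other two. Thus
$$
\frac{\kappa_i}{\lambda_i} + \sum_{i>j>k} p_{ijk} \leq C + \sum_{l>i}\ \sum_{l>j>k} p_{ljk} \quad \text{for each fixed } i \, .
$$
Downward induction on $i$ bounds all $\kappa_i/\lambda_i$ and all $p_{ijk}$. As $y_2 \geq \lambda_k$ and $y_3 \geq \lambda_i$, we have $p_{ijk} \geq c_{ijk}^2/(2\lambda_j)$. Therefore
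\begin{equation} \label{eq:median}
\kappa_i \leq C\lambda_i \, , \qquad c_{ijk}^2 \leq C \operatorname{median}(\lambda_i,\lambda_j,\lambda_k) \, , \qquad |[e_j,e_k]|_Q^2 \leq C\max(\lambda_j,\lambda_k) \, ,
\end{equation}
where the last bound follows from the first two and from $|[e_j,e_k]_{\fh}|_Q^2 \leq \kappa_j$.

The $\lambda_1$-eigenspace is an $\sH$-submodule, and by \eqref{eq:median} the Casimir operator $-\sum_a(\ad Y_a)^2$ is at most $C\lambda_1$ on it. This operator does not depend on $t$, so it vanishes on the eigenspace if $L$ is large. Hence $X \in \fm_0$. The form $X^{\flat}$ is pulled back from $M/\fn$, and
$$
|\dd X^{\flat}|^2 = 2\sum_{j<k} c_{1jk}^2\,\frac{\lambda_1}{\lambda_j\lambda_k} \, .
$$
By \eqref{eq:median}, each summand is at most $C\lambda_1/\lambda_k$. For a second bound, consider the homogeneous cubic polynomial $\phi(U,V,W) = Q([U,V],W)$ on $(\fg/\fn)^3$, whose gradient is $([V,W],[W,U],[U,V])$. The {\L}ojasiewicz inequality at the origin (recalled in Appendix \ref{sect:app}) and scaling give $\beta>0$ such that $|\phi| \leq C|\operatorname{grad}\phi|^{1+\beta}$ on triples of unit vectors. By \eqref{eq:median} we get $c_{1jk}^2 \leq C\lambda_k^{1+\beta}$, so each summand is also at most $C\lambda_k^{\beta}$. Finally, $\min(\lambda_1/\lambda_k,\lambda_k^{\beta}) \leq \lambda_1^{\beta/(1+\beta)}$.
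\end{proof}

Let $\mathfrak{d}$ be the space of derivations of $\fg$ that vanish on $\fh$. Every $D \in \mathfrak{d}$ preserves $\fm$, and acts on invariant symmetric $2$-tensors by $D\cdot h \coloneqq -h(D\,\cdot,\cdot) - h(\cdot,D\,\cdot)$. Since $M$ is simply connected, the automorphisms $e^{-rD}$ induce diffeomorphisms of $M$ that fix $o$. Their generator $V_D$ satisfies $\mathcal{L}_{V_D}h = D\cdot h$. For an invariant vector field $X \in \fm_0$, we have $\ad X \in \mathfrak{d}$ and $\mathcal{L}_Xh = (\ad X)\cdot h$.

\begin{lemma} \label{lem:forward}
There is $C>0$ such that, for all $D \in \mathfrak{d}$, $X \in \fm_0$ and $t_0 \leq -2$,
$$
|\tr(D \circ \ad X)| \leq |t_0|^C\, |D \cdot \bar g(t_0)|_{\bar g(t_0)}\, |X|_{\bar g(t_0)} \, .
$$
\end{lemma}

\begin{proof}
If $D\cdot g(-1)=0$, then $V_D$ is a Killing field vanishing at $o$. Since $\fg$ is the full isometry algebra, $D|_{\fm} = \ad Y|_{\fm}$ for some $Y \in \fh$. As $\ad X$ vanishes on $\fh$, we get $\tr(D\circ \ad X) = -Q(Y,X) = 0$. By linear algebra in the fixed space $\mathfrak{d}$, it follows that for every $D \in \mathfrak{d}$
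\begin{equation} \label{eq:linalg}
|\tr(D\circ\ad X)| \leq C\,|D\cdot g(-1)|_{g(-1)}\,|X|_{g(-1)} \, .
\end{equation}

To move from time $t_0$ to time $-1$, we evolve $V_D$ by the heat equation for approximate Killing fields, as in \cite{Bre20}. Let $W(t) \in \fm_0$ solve the linear ODE
$$
W' = (\dv h)^{\sharp} \, , \quad W(t_0)=0 \, , \quad \text{where } h(t) \coloneqq \mathcal{L}_{V_D+W(t)}\,g(t) \, .
$$
The tensor $h$ is invariant, so its trace is constant in space. Hence the linearization of $-2\Ric$ at $g(t)$ sends $h$ to $\Delta_Lh - \mathcal{L}_{(\dv h)^{\sharp}}g$, where $\Delta_L h = \Delta h + \Rm * h$ is the Lichnerowicz Laplacian. By diffeomorphism invariance, this expression equals $\mathcal{L}_{V_D+W}(-2\Ric)$. Therefore $\partial_th = \Delta_Lh$, and
$$
\partial_t|h|^2 \leq -2|\nabla h|^2 + \tfrac{C}{|t|}|h|^2 \, , \quad \text{so that} \quad |h(-1)|^2 + \int_{t_0}^{-1}|\nabla h|^2\,\dd t \leq |t_0|^C|h(t_0)|^2 \, .
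$$
By \eqref{eq:typeI} and the Cauchy--Schwarz inequality, $|W(-1)|_{g(-1)} \leq |t_0|^C|h(t_0)|$. Since $D\cdot g(-1) = h(-1) - \mathcal{L}_{W(-1)}g(-1)$, we obtain $|D\cdot g(-1)|_{g(-1)} \leq |t_0|^C|D\cdot g(t_0)|_{g(t_0)}$. The last norm is scale-invariant, and the claim follows from \eqref{eq:linalg} and \eqref{eq:typeI}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bracket}]
Suppose that $q$ is unbounded. We reach a contradiction in three steps. \smallskip

\noindent\emph{Step 1: The function $q$ grows like a power of $|t|$.}

The function $q$ is locally Lipschitz. Where it is differentiable, we may differentiate with a maximizer $X$ held fixed, which gives
$$
|t|\,(\log q)' = -1 + 2\Ric(X,X) \, .
$$
By Lemma \ref{lem:closed} and \eqref{eq:bochner}, after enlarging $L$, the right-hand side is at most $-\frac12$ whenever $q \geq L$. Thus, once $q$ exceeds $L$, it exceeds $L$ at all earlier times, and $q(t) \geq c|t|^{1/2}$. \smallskip

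\noindent\emph{Step 2: There are invariant vector fields with bounded derivatives on which $Q$ is large.}

Take $t_n \to -\infty$, and work with the metric $g_n \coloneqq \bar g(t_n)$. Let $X_n'$ realize $q(t_n)$, so that $Q(X_n',\cdot) = q(t_n)\,g_n(X_n',\cdot)$ on $\fm$. For large $n$, Lemma \ref{lem:closed} and \eqref{eq:bochner} give $X_n' \in \fm_0$ and $|\nabla X_n'|^2 \leq C_0$. The operator $-\Delta = \nabla^*\nabla$ is symmetric and non-negative on $\fm_0$. Let $\mathcal{E}_n$ be the sum of its eigenspaces with eigenvalue at most $2C_0$, and let $X_n$ be the orthogonal projection of $X_n'$ to $\mathcal{E}_n$. Then $\frac12 \leq |X_n|^2 = g_n(X_n,X_n') \leq 1$, and so
$$
\Lambda_n^2 \coloneqq Q(X_n,X_n) \geq \frac{Q(X_n,X_n')^2}{Q(X_n',X_n')} \geq \tfrac14\,q(t_n) \geq c|t_n|^{1/2} \, .
$$
For $Y \in \mathcal{E}_n$ we have $\Delta Y \in \mathcal{E}_n$ and $|\Delta Y| \leq 2C_0|Y|$. Moreover,
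$$
|\nabla^{k+1}Y|^2 = -\langle\Delta\nabla^kY,\nabla^kY\rangle \, , \qquad \Delta\nabla^kY = \nabla^k\Delta Y + \sum_{i \leq k}\nabla^i\Rm * \nabla^{k-i}Y \, .
$$
By induction and \eqref{eq:typeI}, $|\nabla^kY| \leq C_k|Y|$ on $\mathcal{E}_n$, uniformly in $n$. Consequently,
\begin{equation} \label{eq:iterated}
|(\mathcal{L}_{X_n})^k g_n| \leq C_k \quad \text{for all } k \, .
\end{equation}

\noindent\emph{Step 3: Rounding the eigenvalues of $\ad X_n$ gives a symmetry to infinite order.}

Set $S_n \coloneqq \Lambda_n^{-1}\ad X_n \in \mathfrak{d}$. We have $\tr S_n^2 = -1$, and the symmetric part of $S_n|_{\fm}$ tends to zero by \eqref{eq:iterated}. So $S_n|_{\fm}$ is bounded, and along a subsequence its matrices in $g_n$-orthonormal bases converge. Label the eigenvalues $z_i^n$ of $S_n$ so that $z_i^n \to z_i$. They are imaginary, come in conjugate pairs and include $0$. Hence the finite set $\Sigma \coloneqq \{z_i+z_j\}$ contains $0$ and all the $z_i$, and $\Sigma = -\Sigma = \overline{\Sigma}$.

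Take disjoint discs of equal radius centered at the points of $\Sigma$. Let $f$ be the holomorphic function that maps each disc to its center, and set $D_n \coloneqq f(S_n)$ for large $n$. This real endomorphism vanishes on $\fh$, and it acts as multiplication by $z_i$ on the generalized eigenspace of $z_i^n$. The bracket of the generalized eigenspaces of $z_i^n$ and $z_j^n$ lies in that of $z_i^n+z_j^n$, and $f(z_i^n+z_j^n) = z_i+z_j$. Therefore $D_n \in \mathfrak{d}$.

For the same reason, if $R_n$ denotes the action of $S_n$ on symmetric bilinear forms on $\fm$, then $D_n$ acts on them as $f(R_n)$. Since $f$ vanishes near $0$, for every $k$ we can write $f(z) = f_k(z)z^k$ with $f_k$ holomorphic. The matrices of $R_n$ converge to a matrix with spectrum in $\Sigma$, so $f_k(R_n)$ is bounded uniformly in $n$ by the Cauchy formula. Now \eqref{eq:iterated} gives
$$
|D_n\cdot g_n| = |f_k(R_n)R_n^kg_n| \leq C_k\Lambda_n^{-k} \leq C_k|t_n|^{-k/4} \quad \text{for all } k \, .
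$$
Taking $k$ large in Lemma \ref{lem:forward}, we find $\tr(D_n\circ\ad X_n) \to 0$. On the other hand,
$$
\tr(D_n\circ\ad X_n) = \Lambda_n\sum_iz_iz_i^n = \Lambda_n(-1+o(1)) \to -\infty \, .
$$
This contradiction proves the theorem.
\end{proof}

\section{Splitting of the flat factor} \label{sect:split}

In this section we prove Theorem \ref{thm:B}. Let $\sN \subset \sG$ be the closed connected subgroup with Lie algebra $\fn$. Being connected and nilpotent, it has a unique maximal compact subgroup $\sZ$, which is a torus, and $\sN/\sZ$ is simply connected. The torus $\sZ$ is normal, and hence central, in $\sG$. We denote its Lie algebra by $\fz$. The compact group $\sN\cap\sH \subset \sZ$ is central and fixes a point, so it is trivial. Therefore
$$
M \to B \coloneqq \sG/\sH\sN
$$
is a principal $\sN$-bundle over a simply connected base. The form $Q$ defines an invariant metric on $B$, which we also call $Q$.

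\begin{proposition} \label{prop:base}
The manifold $B$ is compact, and $c|t|\,Q \leq \check g(t) \leq C|t|\,Q$ for all $t \leq -1$.
\end{proposition}

\begin{proof}
The lower bound is Theorem \ref{thm:bracket}. By \eqref{eq:dist}, any two points $b,b' \in B$ satisfy
\begin{equation} \label{eq:distB}
\limsup_{t \to -\infty}\ |t|^{-1/2}\,\mathtt{d}_{\check g(t)}(b,b') \leq C \, ,
\end{equation}
with $C$ independent of the points. Hence $(B,Q)$ has finite diameter, and is compact.

Suppose that the upper bound fails along $t_n \to -\infty$. In the notation of the proof of Lemma \ref{lem:closed}, we may assume that the bases $\{e_i\}$ converge, that $\lambda_1,\dots,\lambda_l$ stay bounded for some $l<d$, and that the other eigenvalues diverge. Let $\mathfrak{p}$ be the limit of $\operatorname{span}(e_1,\dots,e_l)$, which is $\Ad(\sH)$-invariant. Theorem \ref{thm:bracket} gives $c_{ijk}^2\lambda_i \leq C\lambda_j\lambda_k$, so $c_{ijk} \to 0$ for $j,k \leq l < i$. Thus $\fh\oplus\mathfrak{p}$ is a subalgebra of $\fg/\fn$, and $\mathfrak{p}$ defines a foliation of $B$ of positive codimension.

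By \eqref{eq:distB}, any two points are joined by curves $[0,1] \to B$ of bounded speed for $\frac1{|t_n|}\check g(t_n)$. With respect to $Q$, these curves are uniformly Lipschitz, and the components of their velocities normal to the foliation tend to zero uniformly. They therefore subconverge to a curve inside one leaf. So $B$ is a single leaf, which is absurd.
\end{proof}

We denote by $\int_B$ the integral with respect to the invariant probability measure on $B$, and by $\|\cdot\|$ the resulting $L^2$-norm of $\sN$-invariant tensors for $g(t)$. Since $\det\Ad(a)|_{\fn}=1$ for all $a \in \sG$, the Riemannian measure of $M$ is locally the product of the measure of $B$ and a fixed Haar measure on the unimodular group $\sN$. Hence
\begin{equation} \label{eq:stokes}
\int_B \dv Y = 0 \quad \text{for every $\sN$-invariant vector field $Y$ on $M$} \, .
\end{equation}

Let $\ell \in \fn^*$ vanish on $[\fn,\fn]+\fz$. It integrates to a homomorphism $\sN \to \R$, and the associated principal $\R$-bundle over $B$ has a section. So there are smooth functions $u$ on $M$ with $\dd u(X) = \ell(X)$ for every Killing field $X \in \fn$. Any two of them differ by a function on $B$, and $\dd u$ is $\sN$-invariant. Define
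$$
e_t(\ell) \coloneqq \min_u\|\dd u\|^2 \, .
$$
This is a positive definite quadratic form in $\ell$. A minimizer $u_t$ is found by solving a Poisson equation on $B$. It can be chosen to depend smoothly on $t$, and it is harmonic by \eqref{eq:stokes}. Minimality, the Bochner formula and \eqref{eq:stokes} give
\begin{equation} \label{eq:e'}
\partial_te_t(\ell) = 2\int_B\Ric(\nabla u_t,\nabla u_t) = -2\|\nabla^2u_t\|^2 \leq 0 \, .
\end{equation}

Let $\sN'$ be the closed normal subgroup $[\sN,\sN]\sZ$ of $\sG$. If $\sN$ is abelian, we also allow $\sN' = \{e\}$. Then $M' \coloneqq M/\sN'$ is a principal bundle over $B$ with abelian group $\sN/\sN'$, whose Lie algebra we call $\fa$, and $u_t$ descends to $M'$. Viewing the elements of $\fa$ as Killing fields on $M'$, we define an inner product on $\fa$ by $w_t(X,X) \coloneqq \|X\|^2$. Let $X_t \in \fa$ be the $w_t$-dual of $\ell$, and set $w_t^*(\ell) \coloneqq \|X_t\|^2$.

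\begin{lemma} \label{lem:poincare}
On $M'$, we have $e_t(\ell) - w_t^*(\ell) = \|\dd u_t - X_t^{\flat}\|^2 \leq C|t|\,\|\nabla X_t\|^2 \leq C'\,w_t^*(\ell)$.
\end{lemma}

\begin{proof}
The equality holds because $\dd u_t(X_t) = \ell(X_t) = w_t^*(\ell)$. For the inequalities, rescale the metric by $1/|t|$. By Theorem \ref{thm:bracket}, the structure constants of $M'$ in an orthonormal basis are then bounded. Hence so is the O'Neill tensor of $M' \to B$, and $|\nabla X| \leq C|X|$ at the base point for every Killing field $X \in \fa$ (see \cite[7.28]{Bes08}). Since $\fa$ is $\Ad(\sG)$-invariant, this holds at every point, which proves the last inequality. As $B$ has bounded diameter, it also gives $c\|X\| \leq |X| \leq C\|X\|$ everywhere.

Let $\{U_a\}$ be an $L^2$-orthonormal basis of $\fa$, and let $\omega^a$ be the dual $1$-forms vanishing on horizontal vectors. By the above, $U_a$, $\omega^a$ and $\dd\omega^a$ are uniformly bounded. Put $\alpha \coloneqq \dd u_t - X_t^{\flat}$. The functions $\varphi_a \coloneqq \alpha(U_a)$ on $B$ have mean zero by the definition of $X_t$, and $\dd\varphi_a = -\iota_{U_a}\dd\alpha$ by Cartan's formula. By Proposition \ref{prop:base}, the Poincar\'e inequality on $B$ holds uniformly, so
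$$
\|\varphi_a\| \leq C\|\dd\varphi_a\| \leq C\|\dd\alpha\| \, .
$$
The form $\eta \coloneqq \alpha - \sum_a\varphi_a\omega^a$ is basic and satisfies $\|\dd\eta\| \leq C\|\dd\alpha\|$. Since $H^1(B,\R)=0$, Hodge theory on $(B,Q)$ and Proposition \ref{prop:base} give a function $\psi$ on $B$ with $\|\eta-\dd\psi\| \leq C\|\dd\eta\|$. Both $\dd u_t$ and $X_t^{\flat}$ are $L^2$-orthogonal to $\dd\psi$. Therefore
\[
\|\alpha\| \leq \|\alpha-\dd\psi\| \leq C\|\dd\alpha\| = 2C\|\nabla X_t\| \, . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We proceed in three steps. \smallskip

\noindent\emph{Step 1: The nilradical is abelian.}

Take $\sN' = [\sN,\sN]\sZ$. By Lemma \ref{lem:poincare} and \eqref{eq:e'}, we have $w_t^* \geq c\,e_t \geq c\,e_{-1}$ on $\fa^*$, so $w_t$ stays bounded as $t \to -\infty$. By the pointwise comparison in the proof of Lemma \ref{lem:poincare}, a fixed basis of $\fa$ has lifts $Y_i(t) \in \fn \subset \fm$ of bounded $g(t)$-norm.

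Suppose that $\fn$ is $k$-step nilpotent with $k \geq 2$. The iterated brackets of $k$ of the $Y_i(t)$ depend only on their classes modulo $[\fn,\fn]+\fz$, so they do not depend on $t$. They span the last non-zero term $\fn_k$ of the lower central series. By Theorem \ref{thm:bracket}, their norms are $O(|t|^{-(k-1)/2})$. Thus $\det\big(g(t)|_{\fn_k}\big) \to 0$ as $t \to -\infty$, contradicting Lemma \ref{lem:ideal}. \smallskip

\noindent\emph{Step 2: If $M$ is non-compact, then $g(-1)$ has a non-zero parallel vector field.}

Since $B$ is compact, $\sN \neq \sZ$, and we can choose $\ell \neq 0$. By Step 1, we can take $\sN' = \{e\}$. The Bochner formula for Killing fields and \eqref{eq:stokes} give $\partial_tw_t(X,X) = -2\|\nabla X\|^2$ for fixed $X \in \fn$. Dually, $\partial_tw_t^*(\ell) = 2\|\nabla X_t\|^2 \geq 0$. By \eqref{eq:e'} and Lemma \ref{lem:poincare}, the function $E(t) \coloneqq e_t(\ell) - w_t^*(\ell) \geq 0$ satisfies
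$$
E' \leq -2\|\nabla X_t\|^2 \leq -\tfrac{c}{|t|}\,E \, , \qquad E(t) \leq C\,w_t^*(\ell) \leq C\,w_{-1}^*(\ell) \, .
$$
The first inequality gives $E(t) \geq |t|^cE(-1)$, and the second then forces $E(-1)=0$. So the non-zero Killing field $X_{-1}$ is a gradient, and hence parallel. \smallskip

\noindent\emph{Step 3: Conclusion.}

By the de Rham theorem, $(M,g(-1)) = \R^k \times M_0$, where $M_0$ is simply connected, homogeneous and has no Euclidean factor. The product of $\R^k$ with the Ricci flow of $M_0$ solves the same ODE as $g(t)$ and agrees with it at $t=-1$. Hence the two coincide, and the flow on $M_0$ is ancient. By Step 2 applied to this flow, $M_0$ is compact.
\end{proof}

\section{Uniqueness of the asymptotic soliton} \label{sect:conv}

We now assume that $M$ is compact and simply connected. Then $\sG$ is compact and $\fn = \fz$ is the center of $\fg$. A closed invariant $1$-form on $M$ is exact, so it vanishes somewhere, and hence everywhere. In other words,
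\begin{equation} \label{eq:dinj}
\text{$\dd$ is injective on the finite-dimensional space of invariant $1$-forms on $M$.}
\end{equation}

Fix a subspace $\ft \subset \fz$, and let $\mathscr{M}_{\ft}$ be the cone of $\Ad(\sH)$-invariant inner products on $\fm/\ft$. An invariant metric can be written uniquely as
\begin{equation} \label{eq:KK}
g = \gamma + \hat g_{ab}\,\omega^a\otimes\omega^b \, ,
\end{equation}
where $\gamma \in \mathscr{M}_{\ft}$, $\hat g = g|_{\ft}$, and the connection form $\omega: \fm \to \ft$ is an $\Ad(\sH)$-invariant projection. Let $F \coloneqq \dd\omega$ and $(F^a\circ_{\gamma}F^b)(X,Y) \coloneqq \langle\iota_XF^a,\iota_YF^b\rangle_{\gamma}$. The functions $\hat g_{ab}$ are constant in space, so the leaves are flat and totally geodesic. By \cite[9.36]{Bes08} (compare \cite{Lott10}), the Ricci flow is equivalent to
\begin{equation} \label{eq:KKflow}
\partial_t\gamma = -2\Ric(\gamma) + \hat g_{ab}\,F^a\circ_{\gamma}F^b \, , \qquad \partial_t\omega = -\delta_{\gamma}F \, , \qquad \partial_t\hat g^{ab} = \tfrac12\langle F^a,F^b\rangle_{\gamma} \, .
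\end{equation}
Set $r \coloneqq -\log|t|$, $\epsilon \coloneqq 1/|t|$ and $x \coloneqq \gamma/|t|$. With a dot denoting $\partial_r$, we obtain the autonomous system
\begin{equation} \label{eq:system}
\dot x = \operatorname{grad}\mathcal{F}(x) + \epsilon\,\hat g_{ab}\,F^a\circ_xF^b \, , \qquad \dot\omega = -\delta_xF \, , \qquad \partial_r\hat g^{ab} = \tfrac{\epsilon}2\langle F^a,F^b\rangle_x \, , \qquad \dot\epsilon = \epsilon \, .
\end{equation}
Here $\mathcal{F}(x) \coloneqq 2\scal(x) + \log\det x$ is an analytic function on $\mathscr{M}_{\ft}$, and its gradient for the metric $\langle\cdot,\cdot\rangle_x$ is $x - 2\Ric(x)$.

By \eqref{eq:dinj}, the operator $\delta_x\dd$ is positive definite on the invariant $1$-forms of $M/\ft$. Variation of constants then gives the following. If $x(r)$ converges in $\mathscr{M}_{\ft}$ and $b(r)$ is bounded as $r \to -\infty$, the equation $\dot\psi = -\delta_x\dd\psi + b$ has exactly one solution that is bounded as $r \to -\infty$, and for $r \ll 0$ it satisfies
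\begin{equation} \label{eq:duhamel}
|\psi(r)| \leq C\int_{-\infty}^re^{-c(r-\rho)}|b(\rho)|\,\dd\rho \, .
\end{equation}

\begin{proposition} \label{prop:t}
There is a subspace $\ft \subset \fz$ for which, as $t \to -\infty$, the metric $x$ stays in a compact subset of $\mathscr{M}_{\ft}$, the form $\omega$ is bounded, and $\hat g$ converges to an inner product $\hat g_{\infty}$ on $\ft$.
\end{proposition}

\begin{proof}
We first use \eqref{eq:KK} with the whole center, so that $\gamma = \check g$ is controlled by Proposition \ref{prop:base}. Denote the other data by $\omega_{\fz}$ and $\hat g_{\fz}$. Fix $\ell \in \fz^*$ and put $F^{\ell} \coloneqq \dd(\ell\circ\omega_{\fz})$ and $F_o \coloneqq F^{\ell}(-1)$. Then $F^{\ell} = F_o + \dd\theta$, where $\theta \coloneqq \ell\circ(\omega_{\fz}(t)-\omega_{\fz}(-1))$ is an invariant $1$-form on $B$. By \eqref{eq:KKflow} and by \eqref{eq:bochner} on $B$, with norms taken for $\check g(t)$,
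$$
\partial_t|\theta|^2 \leq 2\Ric(\check g)(\theta^{\sharp},\theta^{\sharp}) - \langle F^{\ell},\dd\theta\rangle \leq -\tfrac12|\dd\theta|^2 - \langle F_o,\dd\theta\rangle \leq \tfrac12|F_o|^2 \leq \frac{C}{t^2} \, .
$$
Since $\hat g_{\fz}^{-1}$ is positive, the last equation in \eqref{eq:KKflow} gives $\int_{-\infty}^{-1}|F^{\ell}|^2\,\dd t < \infty$. By \eqref{eq:dinj} and Proposition \ref{prop:base}, we have $|\theta|^2 \leq C|t|\,|\dd\theta|^2 \leq C|t|(|F^{\ell}|^2+|F_o|^2)$, so $|\theta|^2$ tends to zero along some sequence of times going to $-\infty$. Integrating from these times gives $|\theta|^2 \leq C/|t|$, that is, $|\theta|_Q \leq C$. Hence $\omega_{\fz}$ is bounded.

The form $\ell\circ\omega_{\fz}$ restricts to $\ell$ on $\fz$. So \eqref{eq:dinj} now gives $c|\ell|^2 \leq t^2|F^{\ell}|^2 \leq C|\ell|^2$ for a fixed norm on $\fz^*$. Integrating the last equation in \eqref{eq:KKflow}, we find
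$$
\hat g_{\fz}(t)^{-1} = P + \tfrac1{|t|}K(t) \, ,
$$
where $P$ is a constant positive semidefinite form on $\fz^*$, and $K(t)$ stays in a compact set of positive definite forms. Let $\ft$ be the image of $P: \fz^* \to \fz$, and write $K$ in blocks with respect to a splitting $\fz = \ft\oplus\ft'$. Then:
\begin{itemize}
\item the quotient inner product on $\fz/\ft$ is $|t|K_{22}^{-1}$;
\item the orthogonal projection $\fz \to \ft$ is $(v,v') \mapsto v - K_{12}K_{22}^{-1}v'$;
\item the inverse of $g(t)|_{\ft}$ is $P + \frac1{|t|}(K_{11} - K_{12}K_{22}^{-1}K_{21})$.
\end{itemize}
Together with Proposition \ref{prop:base} and the bound on $\omega_{\fz}$, these three formulas give the three claims.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $\ft$ be as in Proposition \ref{prop:t}, so that claim ii) holds. By \eqref{eq:system}, we have $\dot x = \operatorname{grad}\mathcal{F}(x) + O(e^r)$. Lemma \ref{lem:loj} shows that $x$ converges to a critical point $x_{\infty}$ of $\mathcal{F}$, that is, $\Ric(x_{\infty}) = \frac12x_{\infty}$. Since $\frac1{|t|}g(t) = x + O(1/|t|)$ in the finite-dimensional space of invariant tensors, claim i) follows.

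The maps $\big(M,\frac1{|t|}g(t)\big) \to M/\sT$ are Riemannian submersions, and their base metrics converge by i). The flat metrics on the fiber $\sT$ are bounded above and tend to zero on $\ft$. For every $\delta>0$, some compact subset of $\ft$ has $\delta$-dense image in $\sT$. So the diameter of the fibers tends to zero, which proves claim iii).

There is a unique connection form $\omega_{\infty}$ with $\delta_{x_{\infty}}\dd\omega_{\infty}=0$. Applying \eqref{eq:duhamel} to $\psi = \omega-\omega_{\infty}$ and $b = -\delta_x\dd\omega_{\infty}$ gives $\omega \to \omega_{\infty}$. Now identify $\fm$ with $\fm/\ft\oplus\ft$ by $X \mapsto (X+\ft,\ \tau^{-1/2}\omega_{\infty}(X))$. Under this identification, $g^{\tau}(t)$ converges to $|t|\,x_{\infty}\oplus\hat g_{\infty}$, locally uniformly in $t$. The subspace $\ft$ remains central, and the $\ft$-component of the bracket is multiplied by $\tau^{-1/2}$. So the brackets converge to that of the direct sum $\fg/\ft\oplus\R^s$, and Lemma \ref{lem:algconv} gives the last claim.
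\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Local convergence is not affected by coverings. By Theorems \ref{thm:B} and \ref{thm:C}, the blow-downs converge to $\R^{k+s}\times(M_0/\ft,|t|\,x_{\infty})$. At time $-1$, this metric satisfies $\Ric + \nabla^2f = \frac12g$, where $f = \frac14|y|^2$ and $y$ is the coordinate on $\R^{k+s}$.
\end{proof}

\section{Ancient solutions with prescribed asymptotics} \label{sect:param}

In this section, $M = \sG/\sH$ is compact and simply connected, and $\sG$ is any compact connected Lie group acting effectively. Formulas \eqref{eq:dinj}--\eqref{eq:duhamel} remain valid in this setting.

\begin{definition}
An \emph{asymptotic datum} $(\ft,\hat g_{\infty},\gamma_o)$ consists of a subspace $\ft$ of the center of $\fg$, an inner product $\hat g_{\infty}$ on $\ft$, and an ancient Ricci flow $\gamma_o(t) \in \mathscr{M}_{\ft}$ such that $\frac1{|t|}\gamma_o(t)$ has a limit $x_{\infty} \in \mathscr{M}_{\ft}$. An invariant ancient flow on $M$, written as in \eqref{eq:KK}, \emph{realizes} the datum if, as $t \to -\infty$, the form $\omega$ is bounded, $\hat g \to \hat g_{\infty}$, and $|\gamma-\gamma_o|_{\gamma_o} = O(|t|^{-\eta})$ for some $\eta>0$.
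\end{definition}

\begin{theorem} \label{thm:param}
The following statements hold.
\begin{itemize}
\item[i)] Every asymptotic datum is realized. The flows realizing it form a $\nu$-parameter family, where $\nu$ is the number of positive eigenvalues of the Hessian of $\mathcal{F}$ at $x_{\infty}$.
\item[ii)] Every ancient homogeneous Ricci flow on $M$ realizes an asymptotic datum, when $\sG$ is taken to be the identity component of its isometry group.
\end{itemize}
\end{theorem}

\begin{proof}
Write $z = (x,\omega,\hat g^{-1},\epsilon)$ for the variables of \eqref{eq:system}, and consider the equilibrium $z_{\infty} = (x_{\infty},\omega_{\infty},\hat g_{\infty}^{-1},0)$, where $\delta_{x_{\infty}}\dd\omega_{\infty}=0$. In the order $\epsilon,x,\omega,\hat g^{-1}$, the linearization at $z_{\infty}$ is block triangular, with diagonal blocks $1$, $\operatorname{Hess}\mathcal{F}$, $-\delta_{x_{\infty}}\dd$ and $0$. So its unstable space $E^u$ has dimension $\nu+1$. The linear functional $\dd\epsilon$ is a left eigenvector with eigenvalue $1$. It therefore vanishes on the center-stable space, and does not vanish on $E^u$.

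Given a datum, put $x_o \coloneqq \gamma_o/|t|$, and let $\omega_o$ be the solution of $\dot\omega = -\delta_{x_o}\dd\omega$ that is bounded as $r \to -\infty$. Then $z_o \coloneqq (x_o,\omega_o,\hat g_{\infty}^{-1},0)$ solves \eqref{eq:system} and tends to $z_{\infty}$ by \eqref{eq:duhamel}. Ricci flows correspond to solutions $z$ with $\epsilon = e^r$. Such a flow realizes the datum if and only if $z-z_o$ decays exponentially as $r \to -\infty$. Indeed, for a flow realizing the datum, the decay of $\omega-\omega_o$ follows from \eqref{eq:duhamel}, and that of $\hat g^{-1}-\hat g_{\infty}^{-1}$ from integrating its equation. The converse is clear.

By Lemma \ref{lem:perron}, the solutions exponentially asymptotic to $z_o$ are parametrized, at times $r_0 \ll 0$, by the vectors $v$ in a fixed ball of $E^u$. The condition $\epsilon = e^r$ reads $\dd\epsilon(v) = e^{r_0}$. For $r_0 \ll 0$, it cuts out a non-empty disc of dimension $\nu$. This proves i).

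For ii), the proof of Theorem \ref{thm:C} shows that the trajectory $z$ of the flow tends to an equilibrium $z_{\infty}$ as above. Apply Lemma \ref{lem:perron} to $z$, with $\dd\epsilon(v) = -e^{r_0}$. This gives a solution with $\epsilon=0$ that is exponentially asymptotic to $z$. Its $x$-component, multiplied by $|t|$, is the required flow $\gamma_o$.
\end{proof}

\begin{remark}
If $x_{\infty}$ is a non-degenerate critical point of $\mathcal{F}$, then $\gamma_o/|t|$ converges exponentially in $r$, and one can take $\gamma_o = |t|\,x_{\infty}$. Letting $\hat g_{\infty}$ vary, the solutions with given $(\ft,x_{\infty})$ then depend on $\nu+\frac12s(s+1)$ parameters, where time translations and rescalings are not factored out.
\end{remark}

\begin{example} \label{ex:irr}
Let $M = S^3\times S^3$ and $\sG = \mathsf{U}(2)\times\mathsf{U}(2)$, so that $B = S^2\times S^2$. Let $\sigma_1,\sigma_2$ be the unit round metrics on the factors of $B$, and let $\omega^1,\omega^2$ be the Hopf connections, normalized so that $\dd\omega^i$ is the area form of $\sigma_i$. Consider
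$$
x_{\infty} = a_1\sigma_1 + a_2\sigma_2 + (b_1\omega^1+b_2\omega^2)^2 \, , \qquad \ft = \fz\cap\ker(b_1\omega^1+b_2\omega^2) \, .
$$
The equation $\Ric(x_{\infty}) = \frac12x_{\infty}$ on $M/\ft$ reads
$$
1-\frac{b_i^2}{2a_i} = \frac{a_i}2 \quad (i=1,2) \, , \qquad \frac{b_1^2}{a_1^2}+\frac{b_2^2}{a_2^2} = 1 \, .
$$
It is solved by $(a_1,a_2,b_1,b_2) = \big(\frac32,\frac65,\frac{\sqrt3}2,\frac{2\sqrt6}5\big)$, for which $b_2/b_1 = \frac{4\sqrt2}5$ is irrational. This is an analogue of the Einstein metrics of Wang and Ziller \cite{WZ90} on one of the locally homogeneous spaces of Kowalski \cite{Kow90}.

By Theorem \ref{thm:param}, there is an ancient homogeneous flow on $S^3\times S^3$ with $\frac1{|t|}g(t) \to x_{\infty}$. Here $\sT$ is the whole $2$-torus. So the Gromov--Hausdorff limit is $(S^2\times S^2,\frac32\sigma_1+\frac65\sigma_2)$, which is not Einstein, while every sequence of blow-downs converges locally to $\R\times(M/\ft,|t|\,x_{\infty})$. This soliton is not locally isometric to a globally homogeneous space. Otherwise, its local Killing fields would extend to the universal cover of that space. We would obtain an action of $\mathsf{SU}(2)\times\mathsf{SU}(2)$ with an isotropy algebra tangent to a dense line in a maximal torus, which is impossible because isotropy groups are closed.
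\end{example}

\begin{remark} \label{rem:KP}
Example \ref{ex:irr} is incompatible with \cite[Theorems 4.1 and 5.1]{KP26}, where the local limit is identified with the product of a flat factor and the Gromov--Hausdorff limit. The discrepancy comes from \cite[Lemma 4.3(iii)]{KP26}: a flat torus can have small diameter although only an irrational direction in its Lie algebra is short. The first main theorem of \cite{KP26} holds as stated, by Theorem \ref{thm:A}.
\end{remark}

\appendix

\section{Backward asymptotics for ordinary differential equations} \label{sect:app}

Both results below are standard, and we include the short proofs. The \emph{{\L}ojasiewicz inequality} \cite{Loj63} states that a real analytic function $\mathcal{F}$ satisfies $|\mathcal{F}-\mathcal{F}(p)|^{\vartheta} \leq C|\operatorname{grad}\mathcal{F}|$ near any point $p$, for some $\vartheta \in [\frac12,1)$.

\begin{lemma}[c.f.\ \cite{HT01}] \label{lem:loj}
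Let $\mathcal{F}$ be an analytic function on an analytic Riemannian manifold. Let $x(r)$, $r \leq 0$, be a curve in a compact set, with $|\dot x-\operatorname{grad}\mathcal{F}(x)| \leq ae^r$ for some $a>0$. Then $x(r)$ converges to a critical point of $\mathcal{F}$ as $r \to -\infty$.
\end{lemma}

\begin{proof}
Put $\Phi \coloneqq \mathcal{F}(x)+\frac12a^2e^{2r}$ and $v \coloneqq |\operatorname{grad}\mathcal{F}(x)|+ae^r \geq |\dot x|$. Then $\dot\Phi \geq \frac14v^2$, so $\Phi$ and $\mathcal{F}(x)$ have a common limit $\Phi_{\infty}$. Cover the set of limit points of $x$ by finitely many neighborhoods on which the {\L}ojasiewicz inequality holds. We obtain $(\Phi-\Phi_{\infty})^{\vartheta} \leq Cv$ for $r \ll 0$, and so $\partial_r(\Phi-\Phi_{\infty})^{1-\vartheta} \geq cv$. Hence $v$ is integrable, and the claim follows.
\end{proof}

\begin{lemma}[Lyapunov--Perron] \label{lem:perron}
Let $z_o(r)$ solve a smooth ODE $\dot z = f(z)$ on an open subset of a vector space, and suppose that it tends to an equilibrium $z_{\infty}$ as $r \to -\infty$. Let $\Pi$ be the spectral projection of $J \coloneqq \dd f|_{z_{\infty}}$ onto its unstable space $E^u$, and let $\eta>0$ be smaller than the real parts of all unstable eigenvalues. There are $\delta,\delta'>0$ such that, for all $r_0 \ll 0$ and all $v \in E^u$ with $|v|<\delta$, exactly one solution $z$ satisfies
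$$
\Pi(z-z_o)(r_0) = v \, , \qquad |z(r)-z_o(r)| \leq \delta'e^{\eta(r-r_0)} \quad \text{for } r \leq r_0 \, .
$$
Every solution exponentially asymptotic to $z_o$ is of this form for $r_0 \ll 0$.
\end{lemma}

\begin{proof}
Write $\xi = z-z_o$ and $R(\xi) = f(z_o+\xi)-f(z_o)-J\xi$. The required solutions are those of
$$
\xi(r) = e^{(r-r_0)J}v - \int_r^{r_0}e^{(r-\rho)J}\,\Pi R(\xi)\,\dd\rho + \int_{-\infty}^re^{(r-\rho)J}(1-\Pi)R(\xi)\,\dd\rho \, .
$$
Both integral operators are bounded for the norm $\sup_{r \leq r_0}e^{-\eta(r-r_0)}|\xi(r)|$, uniformly in $r_0$. The Lipschitz constant of $R$ on $\{|\xi| \leq \delta'\}$ is as small as we wish when $\delta'$ is small and $r_0 \ll 0$. The contraction principle gives the first claim. Uniqueness for any smaller exponent $\eta'>0$ gives the second.
\end{proof}

\begin{thebibliography}{BWZ04}

\bibitem[AK75]{AK75} D.~V. Alekseevskii and B.~N. Kimel'fel'd, \emph{Structure of homogeneous Riemannian spaces with zero Ricci curvature}, Funct. Anal. Appl. \textbf{9} (1975).

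\bibitem[Bes08]{Bes08} A.~L. Besse, \emph{Einstein manifolds}, Classics in Mathematics, Springer, 2008.

\bibitem[B\"oh15]{Boe15} C.~B\"ohm, \emph{On the long time behavior of homogeneous Ricci flows}, Comment. Math. Helv. \textbf{90} (2015).

\bibitem[BL18]{BL18} C.~B\"ohm and R.~A. Lafuente, \emph{Immortal homogeneous Ricci flows}, Invent. Math. \textbf{212} (2018).

\bibitem[BLS19]{BLS19} C.~B\"ohm, R.~A. Lafuente and M.~Simon, \emph{Optimal curvature estimates for homogeneous Ricci flows}, Int. Math. Res. Not. (2019), arXiv:1604.02625.

\bibitem[BWZ04]{BWZ04} C.~B\"ohm, M.~Wang and W.~Ziller, \emph{A variational approach for compact homogeneous Einstein manifolds}, Geom. Funct. Anal. \textbf{14} (2004).

\bibitem[Bre20]{Bre20} S.~Brendle, \emph{Ancient solutions to the Ricci flow in dimension 3}, Acta Math. \textbf{225} (2020).

\bibitem[CZ11]{CZ11} X.~Cao and Q.~S. Zhang, \emph{The conjugate heat equation and ancient solutions of the Ricci flow}, Adv. Math. \textbf{228} (2011).

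\bibitem[CZ06]{CZ06} B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. \textbf{74} (2006).

\bibitem[CCZ26]{CCZ26} H.~Chen, Z.~Chen and F.~Zhu, \emph{Blow-down limits and collapse of immortal homogeneous Ricci flows}, arXiv:2612.25646.

\bibitem[Gui73]{Gui73} Y.~Guivarc'h, \emph{Croissance polynomiale et p\'eriodes des fonctions harmoniques}, Bull. Soc. Math. France \textbf{101} (1973).

\bibitem[Ham95]{Ham95} R.~S. Hamilton, \emph{The formation of singularities in the Ricci flow}, Surveys in Differential Geometry II, International Press, 1995.

\bibitem[HT01]{HT01} S.-Z. Huang and P.~Tak\'a\v{c}, \emph{Convergence in gradient-like systems which are asymptotically autonomous and analytic}, Nonlinear Anal. \textbf{46} (2001).

\bibitem[Jen73]{Jen73} J.~W. Jenkins, \emph{Growth of connected locally compact groups}, J. Funct. Anal. \textbf{12} (1973).

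\bibitem[Kot10]{Kot10} B.~Kotschwar, \emph{Backwards uniqueness for the Ricci flow}, Int. Math. Res. Not. (2010).

\bibitem[Kow90]{Kow90} O.~Kowalski, \emph{Counter-example to the ``second Singer's theorem''}, Ann. Global Anal. Geom. \textbf{8} (1990).

\bibitem[KP26]{KP26} A.~M. Krishnan and F.~Pediconi, \emph{On the long time behavior of ancient homogeneous Ricci flows}, arXiv:2602.15661, version of February 2026.

\bibitem[KPS25]{KPS25} A.~M. Krishnan, F.~Pediconi and S.~Sbiti, \emph{Toral symmetries of collapsed ancient solutions to the homogeneous Ricci flow}, arXiv:2312.01469.

\bibitem[Lau12]{Lau12} J.~Lauret, \emph{Convergence of homogeneous manifolds}, J. Lond. Math. Soc. \textbf{86} (2012).

\bibitem[{\L}oj63]{Loj63} S.~{\L}ojasiewicz, \emph{Une propri\'et\'e topologique des sous-ensembles analytiques r\'eels}, Les \'Equations aux D\'eriv\'ees Partielles, CNRS, Paris, 1963.

\bibitem[Lot07]{Lott07} J.~Lott, \emph{On the long-time behavior of type-III Ricci flow solutions}, Math. Ann. \textbf{339} (2007).

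\bibitem[Lot10]{Lott10} J.~Lott, \emph{Dimensional reduction and the long-time behavior of Ricci flow}, Comment. Math. Helv. \textbf{85} (2010).

\bibitem[LW17]{LW17} P.~Lu and Y.~K. Wang, \emph{Ancient Ricci flow solutions on bundles}, arXiv:1606.01112.

\bibitem[Nab10]{Na10} A.~Naber, \emph{Noncompact shrinking four solitons with nonnegative curvature}, J. Reine Angew. Math. \textbf{645} (2010).

\bibitem[Ped19]{Ped19} F.~Pediconi, \emph{Diverging sequences of unit volume invariant metrics with bounded curvature}, Ann. Global Anal. Geom. \textbf{56} (2019).

\bibitem[PS22]{PS22} F.~Pediconi and S.~Sbiti, \emph{Collapsed ancient solutions of the Ricci flow on compact homogeneous spaces}, Proc. Lond. Math. Soc. \textbf{125} (2022).

\bibitem[Shi89]{Shi89} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. \textbf{30} (1989).

\bibitem[WZ90]{WZ90} M.~Wang and W.~Ziller, \emph{Einstein metrics on principal torus bundles}, J. Differential Geom. \textbf{31} (1990).

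\end{thebibliography}

\end{document}
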